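\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}

\title{Factorization norms and optimal bounds for monochromatic submatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Boolean matrix with $\gamma_2$-norm or normalized trace norm at most $\gamma$ has a monochromatic submatrix on a $2^{-O(\gamma)}$ fraction of its rows and columns. This improves the bound $2^{-O(\gamma^3)}$ of Balla, Hambardzumyan and Tomon, and it is optimal up to the constant in the exponent.

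More strongly, if the $\gamma_2$-norm is at most $\gamma$, then a $2^{-O(\gamma)}$ fraction of the one entries form a blocky matrix. This is also optimal, and it replaces a doubly exponential bound of Goh and Hatami. As a consequence, we obtain a sharp Zarankiewicz-type theorem at every density. We also extend the main theorem to integer matrices.
\end{abstract}

\maketitle

\section{Introduction}

The factorization norm $\gamma_2(M)$ of a real matrix $M$ is the least $\gamma$ for which one can assign vectors $u_x$ to the rows and $v_y$ to the columns so that
$$M(x,y)=\langle u_x,v_y\rangle\qquad\text{and}\qquad \|u_x\|\,\|v_y\|\leq\gamma\qquad\text{for all }x,y.$$
Call a submatrix of a Boolean matrix \emph{monochromatic} if it is all-zeros or all-ones. Throughout, $\gamma\geq 1$, and all implied constants are absolute.

Hambardzumyan, Hatami and Hatami \cite{HHH} conjectured that a bound on $\gamma_2(M)$ forces a monochromatic submatrix of linear size. Balla, Hambardzumyan and Tomon \cite{BHT} proved this: if $\gamma_2(M)\leq\gamma$, then some monochromatic submatrix uses a $2^{-O(\gamma^3)}$ fraction of the rows and of the columns. To our knowledge, this bound has not been improved since. In the other direction, for every integer $\gamma\geq3$ they constructed arbitrarily large $n\times n$ Boolean matrices of $\gamma_2$-norm at most $\gamma$ with no monochromatic $t\times t$ submatrix for $t>2^{3-\gamma}n$ \cite[Theorem 1.4]{BHT}. Our main result shows that this construction has the correct order in the exponent.

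\begin{theorem}[Main theorem]\label{thm:main}
Every $m\times n$ Boolean matrix $M$ with $\gamma_2(M)\leq\gamma$ has a monochromatic submatrix with at least $2^{-O(\gamma)}m$ rows and at least $2^{-O(\gamma)}n$ columns.
\end{theorem}

As in \cite{BHT}, the hypothesis can be weakened to a bound on the normalized trace norm $\|M\|_{\tr}/\sqrt{mn}$, which never exceeds $\gamma_2(M)$.

\begin{corollary}\label{cor:trace}
The conclusion of Theorem \ref{thm:main} holds for every $m\times n$ Boolean matrix $M$ with $\|M\|_{\tr}\leq\gamma\sqrt{mn}$.
\end{corollary}

If $M$ is sparse, then Theorem \ref{thm:main} finds an all-zeros submatrix and says little about the one entries. To describe these, call a Boolean matrix \emph{blocky} if its one entries form a union of all-ones submatrices, no two of which share a row or a column. Write $|M|$ for the number of one entries of $M$. Goh and Hatami \cite{GH} proved that if $\gamma_2(M)\leq\gamma$, then there is a blocky matrix $B$ with $B\leq M$ entrywise and $|B|\geq|M|/2^{2^{O(\gamma)}}$. We remove one exponential.

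\begin{theorem}\label{thm:blocky}
For every Boolean matrix $M$ with $\gamma_2(M)\leq\gamma$, there is a blocky matrix $B\leq M$ with $|B|\geq 2^{-O(\gamma)}|M|$.
\end{theorem}

This yields a Zarankiewicz-type form of the main theorem, valid at all densities. It was proved with an unspecified dependence on $\gamma$ in \cite[Theorem 1.6]{BHT}, and with a doubly exponential one in \cite{GH}.

\begin{corollary}\label{cor:zar}
Let $M$ be an $m\times n$ Boolean matrix with $\gamma_2(M)\leq\gamma$ and $|M|=pmn>0$. Then $M$ has an all-ones submatrix with at least $2^{-O(\gamma)}pm$ rows and at least $2^{-O(\gamma)}pn$ columns.
\end{corollary}

Corollary \ref{cor:zar} is sharp in $p$ and $\gamma$ simultaneously. To see this, take the construction of \cite{BHT} or its complement, whichever has more ones, and place $k$ copies of it along the diagonal. The result is an $N\times N$ matrix of $\gamma_2$-norm at most $\gamma+1$ and density $p\in[\frac1{2k},\frac1k]$, with no all-ones $t\times t$ submatrix for $t>2^{4-\gamma}pN$. It follows that Theorem \ref{thm:blocky} is sharp too, up to the constant in the exponent.

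Finally, we consider integer matrices, for which \cite[Corollary 1.3]{BHT} gives a constant submatrix of relative size $2^{-\gamma^{O(\gamma)}}$.

\begin{theorem}\label{thm:integer}
Let $k$ be a positive integer, and let $M$ be an $m\times n$ matrix with entries in $\{-k,\dots,k\}$ and $\gamma_2(M)\leq\gamma$. Then $M$ has a constant submatrix with at least $2^{-O(k\gamma)}m$ rows and at least $2^{-O(k\gamma)}n$ columns. In particular, the fraction $2^{-O(\gamma^2)}$ can be achieved in every integer matrix with $\gamma_2(M)\leq\gamma$.
\end{theorem}

The exponent has the optimal order when $k$ is bounded. We do not know whether $2^{-O(\gamma)}$ holds for all integer matrices. We also do not determine the best constant in the exponent of Theorem \ref{thm:main}.

\subsection{The method}
The argument of \cite{BHT} repeatedly lowers the $\gamma_2$-norm by $\Omega(1/\gamma)$, each time shrinking the matrix by a factor $2^{O(\gamma)}$. We instead put probability distributions on the rows and the columns, and minimize the weighted trace norm plus an entropy penalty. The second-order condition at a minimizer bounds the variance of every quadratic form in the factorization vectors. This in turn makes the third moment of the entries much smaller than the second, unless the second is large. For a Boolean matrix the two moments are equal, so the weighted density is either zero or at least an absolute constant. Using this gap twice, once for $M$ and once for its complement, proves the main theorem.

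Trace norms were used to find large submatrices of low rank matrices by Sudakov and Tomon \cite{ST}. The general strategy of studying a minimizer of an entropy functional is familiar from the work of Gowers, Green, Manners and Tao \cite{GGMT}. Optimizing over linear changes of coordinates is reminiscent of the argument of Regev and Stephens-Davidowitz \cite{RS}. We use no results from these papers.

\medskip
\textbf{Organization.} Section \ref{sect:applications} discusses consequences and related work, and Section \ref{sect:prelim} sets up notation. The density gap is established in Section \ref{sect:stable}. We prove Theorem \ref{thm:main} and Corollary \ref{cor:trace} in Section \ref{sect:mono}, Theorem \ref{thm:blocky} and Corollary \ref{cor:zar} in Section \ref{sect:blocky}, and Theorem \ref{thm:integer} in Section \ref{sect:integer}.

\section{Applications}\label{sect:applications}

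\subsection{Communication complexity}
A Boolean matrix of rank $r$ has $\gamma_2$-norm at most $\sqrt r$, see \cite{LS}. Thus Theorem \ref{thm:main} contains the theorem of Sudakov and Tomon \cite{ST} on the Log-rank conjecture, which gives a monochromatic submatrix of relative size $2^{-O(\sqrt r)}$. It shows that the $\gamma_2$-norm alone accounts for this bound. Similarly, Theorem \ref{thm:integer} is a $\gamma_2$-analogue of a result of Hunter, Milojevi\'c, Sudakov and Tomon \cite{HMST}, who found constant submatrices of relative size $2^{-O(k\sqrt r)}$ in rank $r$ matrices with entries in $\{0,\dots,k\}$.

\subsection{Operator theory and harmonic analysis}
For $f:\mathbb F_2^d\to\{0,1\}$, the matrix $M(x,y)=f(x+y)$ has $\gamma_2(M)=\|\hat f\|_1$. Tsang, Wong, Xie and Zhang \cite{TWXZ} showed that $f$ is constant on an affine subspace of codimension $O(\|\hat f\|_1)$. Theorem \ref{thm:main} gives a submatrix of the corresponding size without any group structure.

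The $\gamma_2$-norm is also the Schur multiplier norm. Beke, Goh, Hatami, Jaffe and Naylor \cite{BGHJN} recently proved that a Boolean matrix of norm at most $\gamma$ is a signed sum of $L=2^{O(\gamma^6)}$ blocky matrices, and Carenini \cite{Car} improved this to $L=2^{O(\gamma^4)}$. The standard deduction from such a decomposition gives monochromatic submatrices of relative size only $2^{-O(L)}$. Our proofs do not use these results, and we do not improve the bound on $L$.

\subsection{Equiangular lines}
Let $\mathcal A$ and $\mathcal B$ be finite sets of unit vectors with $\langle a,b\rangle=\pm\alpha$ for all $a\in\mathcal A$ and $b\in\mathcal B$, where $0<\alpha\leq1$. The Boolean matrix with entries $\frac12(1+\langle a,b\rangle/\alpha)$ has $\gamma_2$-norm at most $1/\alpha$. Hence, the inner product is constant between two subsets containing a $2^{-O(1/\alpha)}$ fraction of $\mathcal A$ and of $\mathcal B$. This sharpens the corresponding application in \cite{BHT}.

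\section{Preliminaries}\label{sect:prelim}

Rows and columns are indexed by finite sets $X$ and $Y$, with $|X|=m$ and $|Y|=n$. The all-ones matrix is $J$.

\subsection{Matrix norms}
We write $\|\cdot\|_{\op}$, $\|\cdot\|_F$ and $\|\cdot\|_{\tr}$ for the operator, Frobenius and trace norms. Recall that $|\tr(AB^T)|\leq\|A\|_{\tr}\|B\|_{\op}$ and
\begin{equation}\label{eq:holder}
2\|UV^T\|_{\tr}\leq\|U\|_F^2+\|V\|_F^2.
\end{equation}
The norm $\gamma_2$ does not increase when rows or columns are deleted, duplicated or replaced by zeros. It is at least the absolute value of every entry, and $\gamma_2(J)=1$. If $\gamma_2(M)\leq\gamma$, then after rescaling we have $M(x,y)=\langle u_x,v_y\rangle$ with $\|u_x\|^2,\|v_y\|^2\leq\gamma$.

\subsection{Entropy}
Let $H$ denote Shannon entropy, with natural logarithms. For distributions $\mu$ on $X$ and $\nu$ on $Y$, put $D(\mu)=\ln m-H(\mu)$ and $D(\nu)=\ln n-H(\nu)$. These are non-negative, and
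\begin{equation}\label{eq:support}
|\supp\mu|\geq e^{-D(\mu)}m,\qquad|\supp\nu|\geq e^{-D(\nu)}n.
\end{equation}
A distribution $\pi$ on $X\times Y$ with marginals $\mu,\nu$ has mutual information $I(\pi)=H(\mu)+H(\nu)-H(\pi)\geq0$. If $\E_\pi h=0$, then $(1+th)\pi$ is a distribution with the same support as $\pi$ for small $|t|$, and
\begin{equation}\label{eq:entropy}
\frac{d^2}{dt^2}H\big((1+th)\pi\big)\Big|_{t=0}=-\E_\pi h^2.
\end{equation}
The same formula holds for distributions on $X$ or on $Y$.

\begin{lemma}\label{lemma:condition}
Let $\pi$ be the product $\mu\times\nu$ conditioned on an event of probability $p>0$, and let $\mu',\nu'$ be the marginals of $\pi$. Then $I(\pi)\leq\ln(1/p)$, $D(\mu')\leq(D(\mu)+1)/p$ and $D(\nu')\leq(D(\nu)+1)/p$.
\end{lemma}

\begin{proof}
The relative entropy of $\pi$ with respect to $\mu\times\nu$ is $\ln(1/p)$. It also equals $I(\pi)$ plus the relative entropies of the two marginals, which are non-negative. Next, $\mu=p\mu'+(1-p)\mu''$ for some distribution $\mu''$. Hence $H(\mu)\leq pH(\mu')+(1-p)\ln m+\ln2$, that is, $pD(\mu')\leq D(\mu)+\ln 2$. The same argument applies to $\nu'$.
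\end{proof}

\subsection{The weighted trace norm}
Given a real matrix $M$ and distributions $\mu,\nu$, let $M_{\mu,\nu}$ be the matrix with entries $\sqrt{\mu(x)\nu(y)}M(x,y)$, and set
$$\tau_M(\mu,\nu)=\|M_{\mu,\nu}\|_{\tr}.$$
This is continuous in $(\mu,\nu)$, and \eqref{eq:holder} gives $\tau_M(\mu,\nu)\leq\gamma_2(M)$.

Let $\sigma_1\geq\dots\geq\sigma_r>0$ be the non-zero singular values of $M_{\mu,\nu}$, and write $M_{\mu,\nu}=\sum_i\sigma_ia_ib_i^T$ for a singular value decomposition. For $x\in\supp\mu$ and $y\in\supp\nu$, define $u_x,v_y\in\mathbb R^r$ by
$$u_x(i)=\sqrt{\sigma_i/\mu(x)}\,a_i(x),\qquad v_y(i)=\sqrt{\sigma_i/\nu(y)}\,b_i(y).$$
We regard $u=u_x$ and $v=v_y$ as random vectors. Then
$$M(x,y)=\langle u_x,v_y\rangle,\qquad\E_\mu uu^T=\E_\nu vv^T=\Sigma:=\diag(\sigma_1,\dots,\sigma_r).$$
We call this a \emph{balanced factorization} of $M$ with respect to $(\mu,\nu)$. Note that $\tr\Sigma=\tau_M(\mu,\nu)$ and $\tr\Sigma^2=\E_{\mu\times\nu}M(x,y)^2$.

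For any symmetric $r\times r$ matrix $S$, the vectors $e^{S/2}u_x$ and $e^{-S/2}v_y$ also factorize $M$ on $\supp\mu\times\supp\nu$. So if $\mu',\nu'$ have the same supports as $\mu,\nu$, then \eqref{eq:holder} gives
\begin{equation}\label{eq:majorant}
2\tau_M(\mu',\nu')\leq\E_{\mu'}u^Te^Su+\E_{\nu'}v^Te^{-S}v,
\end{equation}
with equality when $(\mu',\nu',S)=(\mu,\nu,0)$. Let $f(x)$ and $g(y)$ have mean zero, and substitute $((1+tf)\mu,(1+tg)\nu,tS)$ for $(\mu',\nu',S)$. The second derivative of the right-hand side of \eqref{eq:majorant} at $t=0$ is then $2Q(f,g,S)$, where
\begin{equation}\label{eq:Q}
Q(f,g,S)=\E_\mu[f\cdot u^TSu]-\E_\nu[g\cdot v^TSv]+\tr(S^2\Sigma).
\end{equation}

\section{Stable pairs of distributions}\label{sect:stable}

This section proves the density gap. It applies to pairs of distributions with the following property.

\begin{definition}
The pair $(\mu,\nu)$ is \emph{stable} for a real matrix $M$ if there is a balanced factorization such that, for every symmetric $S$,
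$$\Var_\mu(u^TSu)\leq\tfrac1{100}\tr(S^2\Sigma)\qquad\text{and}\qquad\Var_\nu(v^TSv)\leq\tfrac1{100}\tr(S^2\Sigma).$$
\end{definition}

\begin{lemma}\label{lemma:third}
Let $(\mu,\nu)$ be stable for $M$, as witnessed by $u,v$, and let $q=\E_{\mu\times\nu}M(x,y)^2$. For $R\subset[r]$, let $W(x,y)=\sum_{k\in R}u_x(k)v_y(k)$. Then
$$\big|\E_{\mu\times\nu}W(x,y)M(x,y)^2\big|\leq6q\left(\tfrac1{100}+\sqrt q\right).$$
\end{lemma}

\begin{proof}
Put $\varepsilon=1/100$, $T_{ijk}=\E_\mu u(i)u(j)u(k)$ and $T'_{ijk}=\E_\nu v(i)v(j)v(k)$. The expectation in question equals $\sum_{i,j\in[r]}\sum_{k\in R}T_{ijk}T'_{ijk}$. By the Cauchy--Schwarz inequality and the symmetry between $u$ and $v$, it suffices to prove that $\sum_{i,j,k}T_{ijk}^2\leq6q(\varepsilon+\sqrt q)$.

Fix $k$, and define
$$c_{ij}=\Cov\big(u(i)u(j),u(k)\big),\qquad S_{ij}=\frac{c_{ij}}{\sigma_i+\sigma_j},\qquad s=\sum_{i,j}\frac{c_{ij}^2}{\sigma_i+\sigma_j}.$$
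Then $\Cov(u^TSu,u(k))=s$ and $\tr(S^2\Sigma)=\frac12\sum_{i,j}S_{ij}^2(\sigma_i+\sigma_j)=s/2$. Since $\Var u(k)\leq\sigma_k$, stability gives $s^2\leq(\varepsilon s/2)\sigma_k$, so $s\leq\varepsilon\sigma_k/2$. For $i,j\geq k$ we have $\sigma_i+\sigma_j\leq2\sigma_k$, and therefore
$$\sum_{i,j\geq k}c_{ij}^2\leq2\sigma_ks\leq\varepsilon\sigma_k^2.$$
Let $z=\E_\mu u$. As $T_{ijk}=c_{ij}+\Sigma_{ij}z(k)$ and $\sum_i\sigma_i^2=q$, we get
$$\sum_{i,j\geq k}T_{ijk}^2\leq2\varepsilon\sigma_k^2+2qz(k)^2.$$

The tensor $T$ is symmetric, and in every triple one of the three indices is smallest. Hence
$$\sum_{i,j,k}T_{ijk}^2\leq3\sum_k\sum_{i,j\geq k}T_{ijk}^2\leq6q(\varepsilon+\|z\|^2).$$
Finally, $\|z\|^4=(\E\langle z,u\rangle)^2\leq z^T\Sigma z\leq\sigma_1\|z\|^2$, so $\|z\|^2\leq\sigma_1\leq\sqrt q$.
\end{proof}

\begin{lemma}\label{lemma:gap}
If $(\mu,\nu)$ is stable for a Boolean matrix $M$, then $\E_{\mu\times\nu}M$ is either zero or at least $1/50$.
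\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma:third} with $R=[r]$, so that $W=M$. The first three moments of $M(x,y)$ are all equal to $q$, so $q\leq6q(\frac1{100}+\sqrt q)$. If $q>0$, then $\sqrt q\geq\frac16-\frac1{100}>\frac17$.
\end{proof}

\section{Large monochromatic submatrices}\label{sect:mono}

We begin with the reduction from the trace norm to the $\gamma_2$-norm, which is the one used in \cite{BHT}.

\begin{proof}[Proof of Corollary \ref{cor:trace} assuming Theorem \ref{thm:main}]
Take a balanced factorization with respect to the uniform distributions, so $\E\|u\|^2=\E\|v\|^2\leq\gamma$. At least half of the rows have $\|u_x\|^2\leq2\gamma$, and at least half of the columns have $\|v_y\|^2\leq2\gamma$. They span a submatrix of $\gamma_2$-norm at most $2\gamma$, to which we apply Theorem \ref{thm:main}.
\end{proof}

One of $M$ and $J-M$ has density at least $1/2$, and $\gamma_2(J-M)\leq\gamma+1\leq2\gamma$. Theorem \ref{thm:main} is therefore a special case of the next statement.

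\begin{theorem}\label{thm:dense}
Let $M$ be an $m\times n$ Boolean matrix with $\gamma_2(M)\leq\gamma$ and $|M|=pmn>0$. Then $M$ has an all-ones submatrix $A\times B$ with $|A||B|\geq p^{150}2^{-O(\gamma)}mn$.
\end{theorem}

The key step is the following lemma, which produces stable pairs. The link between entropy inequalities and correlation that underlies part (i) is classical, see \cite{AG}.

\begin{lemma}\label{lemma:main}
Let $N$ be a real matrix, let $\Omega\subset X\times Y$ be non-empty, and let $K\geq3$. For a distribution $\pi$ with marginals $\mu,\nu$, define
$$\Phi_{N,K}(\pi)=D(\mu)+D(\nu)+K\,I(\pi)+800\,\tau_N(\mu,\nu).$$
Suppose that $\pi$ minimizes $\Phi_{N,K}$ among the distributions supported in $\Omega$. Then
\begin{enumerate}
\item[(i)] $|\Cov_\pi(a(x),b(y))|\leq\frac1{K-1}\sqrt{\Var_\mu(a)\Var_\nu(b)}$ for all real functions $a,b$;
\item[(ii)] $(\mu,\nu)$ is stable for $N$.
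\end{enumerate}
\end{lemma}

A minimizer always exists, by continuity and compactness.

\begin{proof}[Proof of Theorem \ref{thm:dense} assuming Lemma \ref{lemma:main}]
Let $\Omega$ be the set of one entries of $M$. All distributions $\pi_i$ below are supported in $\Omega$, and $\mu_i,\nu_i$ denote their marginals.

\medskip\noindent\textbf{Step 1.} We first reach constant density. Let $\pi_0$ be uniform on $\Omega$. Then $D(\mu_0)+D(\nu_0)+I(\pi_0)=\ln(mn)-H(\pi_0)=\ln(1/p)$. So a minimizer $\pi_1$ of $\Phi_{M,3}$ satisfies
$$D(\mu_1)+D(\nu_1)\leq\Phi_{M,3}(\pi_0)\leq3\ln(1/p)+800\gamma.$$
The pair $(\mu_1,\nu_1)$ is stable for $M$. Also, $(\mu_1\times\nu_1)(\Omega)>0$, because $\pi_1$ is supported in $\Omega$. By Lemma \ref{lemma:gap}, we have $(\mu_1\times\nu_1)(\Omega)\geq1/50$. Let $\pi_2$ be $\mu_1\times\nu_1$ conditioned on $\Omega$. Lemma \ref{lemma:condition} gives
$$I(\pi_2)\leq\ln50,\qquad D(\mu_2)+D(\nu_2)\leq150\ln(1/p)+O(\gamma).$$

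\medskip\noindent\textbf{Step 2.} We now remove the zeros. Put $N=J-M$ and $K=200\gamma+1$, and let $\pi_3$ minimize $\Phi_{N,K}$. Since $I(\pi_2)$ is bounded and $\gamma_2(N)\leq2\gamma$,
\begin{equation}\label{eq:cost}
D(\mu_3)+D(\nu_3)\leq\Phi_{N,K}(\pi_2)\leq150\ln(1/p)+O(\gamma).
\end{equation}
Take a balanced factorization of $N$ with respect to $(\mu_3,\nu_3)$. As $N$ vanishes on $\Omega$, we have $\E_{\pi_3}N=0$. Thus Lemma \ref{lemma:main}(i) gives
$$\E_{\mu_3\times\nu_3}N=-\sum_i\Cov_{\pi_3}\big(u(i),v(i)\big)\leq\frac1{K-1}\sum_i\sigma_i\leq\frac{2\gamma}{200\gamma}<\frac1{50}.$$
But $(\mu_3,\nu_3)$ is stable for the Boolean matrix $N$, so Lemma \ref{lemma:gap} forces $\E_{\mu_3\times\nu_3}N=0$. Therefore $\supp\mu_3\times\supp\nu_3$ is an all-ones submatrix of $M$. It has the required size by \eqref{eq:support} and \eqref{eq:cost}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:main}]
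Fix a balanced factorization of $N$ with respect to $(\mu,\nu)$. Let $h$ be a function on $\supp\pi$ with $\E_\pi h=0$, and let $S$ be symmetric. The distribution $\pi_t=(1+th)\pi$ has marginals $\mu_t=(1+tf)\mu$ and $\nu_t=(1+tg)\nu$, where $f(x)=\E_\pi[h\mid x]$ and $g(y)=\E_\pi[h\mid y]$. By \eqref{eq:majorant}, $\Phi_{N,K}(\pi_t)$ is at most
$$\phi(t)=\ln(mn)+(K-1)\big(H(\mu_t)+H(\nu_t)\big)-KH(\pi_t)+400\big(\E_{\mu_t}u^Te^{tS}u+\E_{\nu_t}v^Te^{-tS}v\big),$$
with equality at $t=0$. The function $\phi$ is smooth near $0$ and has a local minimum there, so $\phi''(0)\geq0$. By \eqref{eq:entropy} and \eqref{eq:Q}, this says that
\begin{equation}\label{eq:second}
K\,\E h^2-(K-1)(\E f^2+\E g^2)+800\,Q(f,g,S)\geq0.
\end{equation}

For (i), we may assume that $a$ and $b$ have mean zero and variance one, and that $\theta=\E_\pi a(x)b(y)\geq0$. Take $h=a(x)+b(y)$ and $S=0$. Then $\E h^2=2(1+\theta)$ and $\E f^2\geq(\E fa)^2=(1+\theta)^2$, and likewise $\E g^2\geq(1+\theta)^2$. Now \eqref{eq:second} gives $K\geq(K-1)(1+\theta)$, that is, $\theta\leq1/(K-1)$.

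For (ii), we use (i) to perturb one marginal while keeping the other fixed. Let $P$ be the operator $(Pa)(y)=\E_\pi[a(x)\mid y]$ from the mean-zero functions in $L^2(\mu)$ to those in $L^2(\nu)$. Its adjoint is $(P^*b)(x)=\E_\pi[b(y)\mid x]$, and by (i) its norm is at most $1/(K-1)$. Given any mean-zero $f\in L^2(\mu)$, put
$$a=(\mathrm{Id}-P^*P)^{-1}f,\qquad h(x,y)=a(x)-(Pa)(y).$$
Then $\E[h\mid x]=f$ and $\E[h\mid y]=0$. Moreover,
$$\E h^2=\E a^2-\E(Pa)^2=\E[af]\leq\frac{\E f^2}{1-(K-1)^{-2}}.$$
Consequently, $K\,\E h^2-(K-1)\E f^2\leq\frac{K-1}{K-2}\E f^2\leq2\E f^2$, and \eqref{eq:second} implies
\begin{equation}\label{eq:onesided}
2\,\E f^2+800\,Q(f,0,S)\geq0\qquad\text{for all mean-zero $f$ and all symmetric $S$}.
\end{equation}
Choose $f=-200(u^TSu-\E u^TSu)$. Then \eqref{eq:onesided} reads
$$-80000\Var_\mu(u^TSu)+800\tr(S^2\Sigma)\geq0,$$
which is the required bound for $u$. Exchanging the roles of rows and columns gives the bound for $v$.
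\end{proof}

\section{Large blocky matrices}\label{sect:blocky}

Here we prove Theorem \ref{thm:blocky}. First, we recall from \cite{GH} why it implies Corollary \ref{cor:zar}.

\begin{proof}[Proof of Corollary \ref{cor:zar} assuming Theorem \ref{thm:blocky}]
Let $B\leq M$ be blocky with $|B|\geq\delta pmn$, where $\delta=2^{-O(\gamma)}$. The blocks with fewer than $\delta pm/2$ rows contain fewer than $\delta pmn/2$ ones in total, as their column sets are disjoint. The same holds for the blocks with fewer than $\delta pn/2$ columns. Some block is of neither kind.
\end{proof}

Say that submatrices are \emph{independent} if no two of them share a row or a column. For an $a\times b$ Boolean matrix $N$ with largest row sum $s$ and largest column sum $t$, put $w(N)=as+bt$. Call $N$ \emph{$\rho$-regular} if $N\neq0$ and $|N|\geq\rho\,w(N)$.

\begin{lemma}\label{lemma:regularize}
Every Boolean matrix $M$ with $\gamma_2(M)\leq\gamma$ has independent $\rho$-regular submatrices with at least $|M|/(288\gamma^4)$ ones in total, where $\rho=1/(2304\gamma^5)$.
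\end{lemma}

\begin{lemma}\label{lemma:regular}
If $N$ is $\rho$-regular and $\gamma_2(N)\leq\gamma$, then there is a blocky matrix $B\leq N$ with $|B|\geq\rho^{O(1)}2^{-O(\gamma)}|N|$.
\end{lemma}

Theorem \ref{thm:blocky} follows by applying Lemma \ref{lemma:regular} to each submatrix given by Lemma \ref{lemma:regularize} and taking the union. It remains to prove the two lemmas. The idea behind the first is that rows of very different degrees occupy different parts of the spectrum of one fixed operator. A short vector $v_y$ cannot have a large component in many of these parts.

\begin{proof}[Proof of Lemma \ref{lemma:regularize}]
We may assume that $M\neq0$. Let $d_x$ and $d_y$ denote the row and column sums of $M$. Put $L=4\gamma$ and $X_j=\{x:L^j\leq d_x<L^{j+1}\}$ for $j\geq0$.

\begin{claim}\label{claim:scales}
There are disjoint sets $Y_j\subset Y$ with $\sum_j|M[X_j\times Y_j]|\geq|M|/(12\gamma^2)$.
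\end{claim}

\begin{proof}
Write $M(x,y)=\langle u_x,v_y\rangle$ with $\|u_x\|^2,\|v_y\|^2\leq\gamma$, and let $G=\sum_yv_yv_y^T$. Then $Gu_x=\sum_yM(x,y)v_y$, so $\langle u_x,Gu_x\rangle=d_x$ and $\|Gu_x\|^2\leq\gamma d_x^2$. Let $\Pi_j$ be the orthogonal projection onto the span of the eigenvectors of $G$ with eigenvalue in $[L^{j-1},L^{j+2})$.

Fix $x\in X_j$, and expand $\langle u_x,Gu_x\rangle$ in an eigenbasis of $G$. The eigenvalues below $L^{j-1}$ contribute at most $L^{j-1}\gamma\leq d_x/4$. Those that are at least $L^{j+2}$ contribute at most $\|Gu_x\|^2/L^{j+2}\leq d_x/4$. Hence
\begin{equation}\label{eq:scale}
\frac{d_x}2\leq\langle u_x,\Pi_jGu_x\rangle\leq\sqrt\gamma\sum_yM(x,y)\|\Pi_jv_y\|.
\end{equation}
Let $e_j(y)=\sum_{x\in X_j}M(x,y)$ and $e(y)=\max_je_j(y)$, so that $\sum_je_j(y)^2\leq e(y)d_y$. Every eigenvalue lies in at most three of the intervals, so $\sum_j\|\Pi_jv_y\|^2\leq3\gamma$. Summing \eqref{eq:scale} over $x$ and applying the Cauchy--Schwarz inequality twice, we get
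$$\frac{|M|}2\leq\sqrt\gamma\sum_y\sum_je_j(y)\|\Pi_jv_y\|\leq\sqrt3\,\gamma\sum_y\sqrt{e(y)d_y}\leq\sqrt3\,\gamma\Big(|M|\sum_ye(y)\Big)^{1/2}.$$
Thus $\sum_ye(y)\geq|M|/(12\gamma^2)$. Place each column $y$ in one set $Y_j$ for which $e_j(y)=e(y)$.
\end{proof}

Apply Claim \ref{claim:scales} again, to the transpose of each non-zero matrix $M_j=M[X_j\times Y_j]$. This gives independent submatrices $N_{j,k}$ with at least $|M|/(144\gamma^4)$ ones in total. The columns of $N_{j,k}$ are those columns of $M_j$ whose sum in $M_j$ lies in $[L^k,L^{k+1})$, and the row sums of $N_{j,k}$ are less than $L^{j+1}$. Therefore,
$$\sum_{j,k}w(N_{j,k})\leq\sum_j|X_j|L^{j+1}+\sum_jL|M_j|\leq2L|M|=8\gamma|M|.$$
The matrices $N_{j,k}$ that are not $\rho$-regular contain at most $8\gamma\rho|M|=|M|/(288\gamma^4)$ ones in total, and we discard them.
\end{proof}

For the second lemma, we find a dense submatrix by counting four-cycles with H\"older's inequality, as in \cite{CHHNPS}. We then choose blocks greedily, as in \cite{GH}.

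\begin{proof}[Proof of Lemma \ref{lemma:regular}]
Let $N$ be $a\times b$, with largest row sum $s$ and largest column sum $t$. Let $N'$ be obtained from $N$ by replacing some rows and columns by zeros, and suppose that $|N'|\geq|N|/2$. We show that $N'$ has an all-ones submatrix $A\times A'$ with
\begin{equation}\label{eq:block}
|A|\geq\delta t,\qquad|A'|\geq\delta s,\qquad\text{where }\delta=\rho^{O(1)}2^{-O(\gamma)}.
\end{equation}

The singular values $\sigma_i$ of $N'$ satisfy $\sum\sigma_i^2=|N'|$ and $\sum\sigma_i\leq\gamma\sqrt{ab}$. By H\"older's inequality, $\sum\sigma_i^4\geq|N'|^3/(\gamma^2ab)$. Let $R_x$ and $C_y$ be the supports of row $x$ and column $y$ of $N'$. Then
$$\sum_i\sigma_i^4=\sum_{(x,y):\,N'(x,y)=1}\big|N'[C_y\times R_x]\big|.$$
Since $|N'|$ is at least both $\rho as/2$ and $\rho bt/2$, some pair $(x,y)$ satisfies
$$\big|N'[C_y\times R_x]\big|\geq\frac{|N'|^2}{\gamma^2ab}\geq\eta st,\qquad\text{where }\eta=\Big(\frac\rho{2\gamma}\Big)^2.$$
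As $|C_y|\leq t$ and $|R_x|\leq s$, this submatrix has density at least $\eta$, at least $\eta t$ rows and at least $\eta s$ columns. Applying Theorem \ref{thm:dense} to it gives \eqref{eq:block}.

Now start with $N'=N$. While $|N'|\geq|N|/2$, select $A\times A'$ as above, and replace the rows in $A$ and the columns in $A'$ by zeros. Each step destroys at most $s|A|+t|A'|\leq2|A||A'|/\delta$ ones. The selected submatrices are independent, and when the process stops they have at least $\delta|N|/4$ entries in total.
\end{proof}

\section{Integer matrices}\label{sect:integer}

The third moment of a matrix with entries of both signs can vanish, so Lemma \ref{lemma:gap} is no longer available. Instead, we use the inequalities $z^2\leq2z^2+z\leq3z^2$, which hold for all integers $z$.

Given $\mu,\nu$ and a real matrix $F$, define the centered matrix
$$F^c(x,y)=F(x,y)-\E_{y'\sim\nu}F(x,y')-\E_{x'\sim\mu}F(x',y)+\E_{\mu\times\nu}F.$$
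The matrix $F^c_{\mu,\nu}$ arises from $F_{\mu,\nu}$ by multiplying on the two sides with the projections onto the orthogonal complements of $\sqrt\mu$ and $\sqrt\nu$. In particular, $\|F^c_{\mu,\nu}\|_{\tr}\leq\gamma_2(F)$. Moreover, for $\lambda>0$ we have $\|F^c_{\mu,\nu}\|_{\op}\leq1/\lambda$ whenever
\begin{equation}\label{eq:bilinear}
\E f^2+\E g^2+2\lambda\,\E_{\mu\times\nu}[f(x)F(x,y)g(y)]\geq0\qquad\text{for all mean-zero }f,g.
\end{equation}

\begin{lemma}\label{lemma:sparse}
Let $c=10^{-8}$, and let $Z$ be an $m\times n$ integer matrix with $\gamma_2(Z)\leq d$, where $d\geq1$. Suppose that $\mu_0,\nu_0$ satisfy $D(\mu_0)+D(\nu_0)\leq d$ and $\E_{\mu_0\times\nu_0}Z(x,y)^2\leq c$. Then $Z$ has an all-zeros submatrix $A\times B$ with $|A||B|\geq e^{-1604d}mn$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:integer} assuming Lemma \ref{lemma:sparse}]
Let $\lambda=4\gamma/c$, and let $(\mu,\nu)$ minimize $D(\mu)+D(\nu)+\lambda\E_{\mu\times\nu}M$. Comparing with the uniform distributions gives $D(\mu)+D(\nu)\leq2k\lambda$. Differentiating twice along $((1+tf)\mu,(1+tg)\nu)$ gives \eqref{eq:bilinear} with $F=M$. Thus
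$$\E_{\mu\times\nu}M^c(x,y)^2\leq\|M^c_{\mu,\nu}\|_{\op}\|M^c_{\mu,\nu}\|_{\tr}\leq\gamma/\lambda=c/4.$$
For $x_0\in X$ and $y_0\in Y$, consider the integer matrix
$$Z(x,y)=M(x,y)-M(x,y_0)-M(x_0,y)+M(x_0,y_0),$$
which has $\gamma_2(Z)\leq4\gamma$. Replacing $M$ by $M^c$ does not change $Z$. After this replacement, the four terms are orthogonal when $x,x_0\sim\mu$ and $y,y_0\sim\nu$ are independent. Hence we can fix $x_0,y_0$ so that $\E_{\mu\times\nu}Z(x,y)^2\leq c$.

By Lemma \ref{lemma:sparse} with $d=2k\lambda$, the matrix $Z$ vanishes on some $A\times B$ with $|A||B|\geq2^{-O(k\gamma)}mn$. Pass to subsets of $A$ and $B$ on which $M(x,y_0)$ and $M(x_0,y)$ are constant, losing a factor of at most $2k+1$ in each. On the resulting submatrix, $M$ is constant. The last assertion of the theorem follows by taking $k=\lfloor\gamma\rfloor$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:sparse}]
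Let $F(x,y)=2Z(x,y)^2+Z(x,y)$. Writing $\sigma_i$ for the singular values of $Z_{\mu,\nu}$, define
$$\Psi(\mu,\nu,\lambda)=D(\mu)+D(\nu)+800\,\tau_Z(\mu,\nu)+\frac{800}\lambda\sum_i\ln(1+\lambda\sigma_i)+\lambda\,\E_{\mu\times\nu}F.$$
All terms are non-negative. Put $\lambda_0=d/c$, fix $\Lambda>\lambda_0$, and let $(\mu,\nu,\lambda)$ minimize $\Psi$ subject to $\lambda_0\leq\lambda\leq\Lambda$. Then
$$\Psi(\mu,\nu,\lambda)\leq\Psi(\mu_0,\nu_0,\lambda_0)\leq d+800d+800d+3d=1604d.$$
Let $q=\E_{\mu\times\nu}Z(x,y)^2$. Since $q\leq\E_{\mu\times\nu}F$, we obtain
\begin{equation}\label{eq:small}
D(\mu)+D(\nu)\leq1604d,\qquad q\leq1604d/\lambda\leq10^{-4}.
\end{equation}
Our goal is to prove that $q=0$ or $\lambda=\Lambda$. Fix a balanced factorization $u,v$ of $Z$ with respect to $(\mu,\nu)$.

\begin{claim}\label{claim:stable}
The pair $(\mu,\nu)$ is stable for $Z$, as witnessed by $u,v$, and $\|F^c_{\mu,\nu}\|_{\op}\leq1/\lambda$.
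\end{claim}

\begin{proof}
We need an analogue of \eqref{eq:majorant} for the logarithmic term. If $UV^T$ has non-zero singular values $s_i$, then
\begin{equation}\label{eq:det}
\prod_i(1+\lambda s_i)^2\leq\det(\mathrm{Id}+\lambda U^TU)\det(\mathrm{Id}+\lambda V^TV).
\end{equation}
Indeed, write $UV^T=P_1\diag(s_i)P_2^T$, where $P_1,P_2$ have orthonormal columns. Put $U_1=P_1^TU$ and $V_1=P_2^TV$. The Cauchy--Binet formula for the block matrices $(\mathrm{Id},\sqrt\lambda U_1)$ and $(\mathrm{Id},\sqrt\lambda V_1)$, followed by the Cauchy--Schwarz inequality, gives
$$\det(\mathrm{Id}+\lambda U_1V_1^T)^2\leq\det(\mathrm{Id}+\lambda U_1^TU_1)\det(\mathrm{Id}+\lambda V_1^TV_1).$$
As $U_1V_1^T=\diag(s_i)$, $U_1^TU_1\preceq U^TU$ and $V_1^TV_1\preceq V^TV$, this proves \eqref{eq:det}.

Let $f,g$ have mean zero, and put $\mu_t=(1+tf)\mu$ and $\nu_t=(1+tg)\nu$. By \eqref{eq:det}, the logarithmic term of $\Psi(\mu_t,\nu_t,\lambda)$ is at most
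$$\frac{400}\lambda\Big(\ln\det(\mathrm{Id}+\lambda\E_{\mu_t}uu^T)+\ln\det(\mathrm{Id}+\lambda\E_{\nu_t}vv^T)\Big).$$
Equality holds at $t=0$, and this expression is concave in $t$. Bound the trace norm term by \eqref{eq:majorant}, with $tS$ in place of $S$. We obtain a smooth upper bound for $\Psi(\mu_t,\nu_t,\lambda)$ with a local minimum at $t=0$. Its second derivative there is non-negative, and the concave term contributes at most zero, so
$$\E f^2+\E g^2+800\,Q(f,g,S)+2\lambda\,\E_{\mu\times\nu}[f(x)F(x,y)g(y)]\geq0.$$
Setting $g=0$ gives \eqref{eq:onesided}, and hence the variance bound for $u$ as before. The bound for $v$ is symmetric. Setting $S=0$ gives \eqref{eq:bilinear}.
\end{proof}

\begin{claim}\label{claim:top}
Let $R=\{i:\lambda\sigma_i>4\}$ and $q_R=\sum_{i\in R}\sigma_i^2$. Then $q_R\leq0.4q$.
\end{claim}

\begin{proof}
Let $W(x,y)=\sum_{i\in R}u_x(i)v_y(i)$. Below, expectations are over $\mu\times\nu$ and products of $W,Z,F$ are entrywise. We have $\E W^2=\E WZ=q_R$ and $\|W_{\mu,\nu}\|_{\tr}=\sum_{i\in R}\sigma_i\leq\lambda q_R/4$. By Lemma \ref{lemma:third} and \eqref{eq:small},
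$$\E WF=q_R+2\,\E WZ^2\geq q_R-0.24q.$$
On the other hand, Claim \ref{claim:stable} gives $\E WF^c\leq q_R/4$.

It remains to bound $F-F^c=a(x)+b(y)-\E F$, where $a$ and $b$ are the row and column averages of $F$. We have $\E(F-F^c)^2=\E a^2+\E b^2-(\E F)^2$ and
$$0\leq a(x)\leq3\,\E_{y\sim\nu}Z(x,y)^2=3u_x^T\Sigma u_x.$$
Stability with $S=\Sigma$ yields
$$\E(u^T\Sigma u)^2\leq q^2+\tfrac1{100}\tr\Sigma^3\leq q^2+\tfrac1{100}q^{3/2}\leq2\cdot10^{-4}q.$$
The same bounds hold for $b$. Therefore $\E(F-F^c)^2\leq36\cdot10^{-4}q$, and so $\E W(F-F^c)\leq0.06q$. Altogether, $q_R-0.24q\leq q_R/4+0.06q$, which proves the claim.
\end{proof}

Now we vary $\lambda$, keeping $\mu$ and $\nu$ fixed. For $\sigma\geq0$,
$$\frac\partial{\partial\lambda}\frac{\ln(1+\lambda\sigma)}\lambda=-\frac1{\lambda^2}\int_0^{\lambda\sigma}\frac t{(1+t)^2}\,dt.$$
This is never positive, and it is at most $-\sigma^2/50$ when $\lambda\sigma\leq4$. By Claim \ref{claim:top},
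$$\frac{\partial\Psi}{\partial\lambda}(\mu,\nu,\lambda)\leq3q-16(q-q_R)\leq-6q.$$
Hence, minimality forces $q=0$ or $\lambda=\Lambda$. In both cases, \eqref{eq:small} gives $q\leq1604d/\Lambda$.

Let $\Lambda\to\infty$ and pass to a convergent subsequence of the pairs $(\mu,\nu)$. The limit satisfies $D(\mu)+D(\nu)\leq1604d$ and $\E_{\mu\times\nu}Z(x,y)^2=0$. By \eqref{eq:support}, the product of its supports is the desired submatrix.
\end{proof}

\end{document}
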